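\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{mainthm}{Theorem 1}
\newtheorem*{maincor}{Corollary 1}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cores}{cor}

\title{Recovering the rational numbers from a pro-2 Galois group}
\author{Claude}
\date{Autonomous unpublished manuscript}

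\begin{document}

\begin{abstract}
Write $G_F(2)$ for the Galois group of the maximal $2$-extension of a field $F$. We show that an arbitrary field $K$ satisfies $G_K(2)\simeq G_\Q(2)$ exactly when it has a $2$-henselian valuation with residue field $\Q$ and $2$-divisible value group. An abstract isomorphism between the maximal quotients of derived length three is already enough. This is the global counterpart of the theorem of Koenigsmann and Strommen on $\Q_2$. It implies the pro-$2$ birational section conjecture over $\Q$ for varieties of any dimension.
\end{abstract}

\maketitle

\section{Introduction}

A recurring theme of field arithmetic is that a Galois group, given only as an abstract profinite group, can force a field to have a particular shape. Artin and Schreier proved this for the group of $\R$, and work of Neukirch, Pop, Efrat and Koenigsmann proved it for the group of $\Q_p$. Koenigsmann and Strommen \cite{KS} showed that a small quotient can suffice: a field with $G_K(2)\simeq G_{\Q_2}(2)$ carries a valuation of $2$-adic type. Min\'a\v{c}, T\^an and Tho \cite{MTT} have since weakened their hypothesis. Pstr\k{a}gowski \cite{Ps} has described all finitely generated maximal pro-$p$ Galois groups of fields containing a primitive $p$-th root of unity.

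Behind these local theorems lies the global question of which fields have the Galois group of $\Q$. The expected answer is that they are henselian with residue field $\Q$, and Koenigsmann \cite{Ko} related this to Grothendieck's birational section conjecture. We answer the question using only a small quotient of the pro-$2$ group. For a profinite group $\Gamma$, let $\Gamma^{(m)}$ be the $m$-th closed derived subgroup, and put $\Gamma^{[m]}=\Gamma/\Gamma^{(m)}$.

\begin{mainthm}
For any field $K$ the following are equivalent.
\begin{enumerate}
\item[(a)] $G_K(2)^{[3]}\simeq G_\Q(2)^{[3]}$ as profinite groups.
\item[(b)] $G_K(2)\simeq G_\Q(2)$ as profinite groups.
\item[(c)] $K$ has characteristic $0$, each element of $K$ is a rational multiple of a square, and no quaternion division algebra over $\Q$ splits over $K$.
\item[(d)] $K$ has a $2$-henselian valuation, possibly trivial, with residue field $\Q$ and $2$-divisible value group.
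\end{enumerate}
The valuation in {\rm (d)} is unique.
\end{mainthm}

In particular, $\Q$ is the only subfield of $\R$ satisfying (a) or (c). The conditions are also equivalent to the bijectivity of the natural map of Witt rings $W(\Q)\to W(K)$, which follows from (d) and implies (c).

\begin{rmk}[Limits of the statement]
The value group in (d) can be any $2$-divisible ordered group $\Gamma$, as $\Q(\!(\Gamma)\!)$ shows. The last clause of (c) cannot be dropped. Indeed, start from the function field of the conic $X^2+Y^2=-1$ and take a maximal subextension of its $2$-closure in which no rational non-square becomes a square. This field has the square classes of $\Q$ but has no ordering.
\end{rmk}

Earlier work falls into two groups. The first assumes that both fields are number fields. Sa\"idi and Tamagawa \cite{ST} recover a number field from the $3$-step solvable quotient of its full Galois group. The preprint \cite{proP} recovers it from the pro-$2$ quotient, assuming the weak $p$-adic Schanuel conjecture. Koymans and Pagano \cite{KP} show that the $2$-step nilpotent quotient does not suffice.

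The second group concerns birational sections over $\Q$. Stix \cite{St}, Hoshi \cite{Ho} and Bresciani \cite{Bre} show that such a section comes from a point under additional hypotheses on the section; see also \cite{GL2}. Theorem 1 makes no hypothesis on $K$ or on the isomorphism.

The proof has two steps. Step 1 shows that (a) implies (c). An abstract isomorphism gives a partial matching of the primes of $\Q$ with themselves, and the $2$-adic six exponentials theorem forces this matching to be the identity. We avoid Schanuel's conjecture by using three imaginary quadratic fields with the same completion at $2$. The prime $2$ needs a computation with norm groups, adapted from \cite{KS} and placed in the appendix.

Step 2 shows that (c) implies (d). The theorem of \cite{KS} gives a place $K\to\Q_2\cup\{\infty\}$, and the main task is to show that its values are algebraic. From a complete family of abelian surfaces we attach a finitely ramified $2$-adic representation of $G_\Q$ to an element of $K$. It is modular by the Fontaine--Mazur theorem at $2$ \cite{OAI}. Two difficulties remain.
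\begin{itemize}
\item The residue fields of $K$ at odd primes may be transcendental, so the Frobenius traces are not known to lie in the expected field. Reciprocity supplies enough primes at which we can control them.
\item Over $\Q_2$ a Tate module does not usually determine an isogeny class. We work in a $2$-adic disc on which it does.
\end{itemize}

Modularity was first applied to birational sections by Stix \cite{St}. As we recall it, a compact quaternionic curve is combined with \cite{OAI} in OpenAI's work on Hilbert's tenth problem over $\Q$, and we borrow that idea. The use of a small centraliser in crystalline cohomology is inspired by Lawrence and Venkatesh \cite{LV}.

In Section 5 we deduce the following.

\begin{maincor}
Let $X$ be a smooth, complete, geometrically connected curve over $\Q$. Every section of $G_{\Q(X)}(2)\to G_\Q(2)$ lies over a unique point of $X(\Q)$.
\end{maincor}

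We treat no number field other than $\Q$, since the modularity theorem we use is stated only there. We do not know whether derived length two suffices in (a).

\section{Preliminaries}

We use \cite{EP} for valuations and \cite{NSW} for Galois cohomology and class field theory. Throughout, $G=G_\Q(2)$. For each place $v$ of $\Q$ we fix a decomposition group $D_v\simeq G_{\Q_v}(2)$ in $G$. Its minimal number of generators is $n_v=\dim_{\F_2}\Q_v^\times/\Q_v^{\times2}$. Thus $n_\infty=1$, $n_2=3$, and $n_q=2$ for odd $q$.

\subsection{Quaternion algebras}

Let $F$ have characteristic different from $2$, and write $\Br_2F$ for the $2$-torsion of its Brauer group. By Merkurjev's theorem, $\Br_2F\simeq K_2(F)/2\simeq H^2(G_F(2),\F_2)$. The class $(a,b)_F$ vanishes exactly when the pair of Kummer characters $G_F(2)\to\F_2^2$ lifts to the unitriangular group $U_3(\F_2)$. This depends only on $G_F(2)^{[2]}$.

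\begin{lemma}\label{res}
A field $K\supseteq\Q$ satisfies {\rm (c)} if and only if the restriction $G_K(2)\to G$ is an isomorphism. In that case $\Br_2K=\Br_2\Q$.
\end{lemma}

\begin{proof}
Every class in $\Br_2\Q$ is a quaternion algebra, and every rational non-square is a slot of a quaternion division algebra. So (c) says that the restriction is bijective on $H^1(-,\F_2)$ and injective on $H^2(-,\F_2)$. By the five-term exact sequence, such a homomorphism of pro-$2$ groups is an isomorphism. The rest is clear.
\end{proof}

\subsection{Results taken from the literature}

A valuation on $F$ is \emph{$2$-henselian} if it extends uniquely to the maximal $2$-extension $F(2)$. If the residue characteristic is not $2$, this means that every element of $1+\mathfrak m$ is a square.

\begin{fact}[{\cite[Theorem 1]{KS}}]\label{KSfact}
If $G_F(2)\simeq G_{\Q_2}(2)$, then $F$ has a $2$-henselian valuation with residue field $\F_2$ in which $2$ has minimal positive value.
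\end{fact}

\begin{fact}[{\cite[Theorem 1.1]{Ps}}]\label{tame}
Let $F$ have characteristic $0$. Suppose that $G_F(2)$ is finitely generated, not procyclic, and not a non-trivial free pro-$2$ product. Then $F$ has a $2$-henselian valuation with non-trivial inertia group in $G_F(2)$.
\end{fact}

\begin{fact}[Six exponentials, \cite{SeExp}]\label{six}
Let $\mathcal L\subset\Qb_2$ be the $\Q$-span of the logarithms of those $2$-adic units which are algebraic over $\Q$. Let $x_1,x_2,x_3\in\mathcal L$ be linearly independent over $\Q$. If $y\in\Qb_2$ and $yx_1,yx_2,yx_3\in\mathcal L$, then $y\in\Q$.
\end{fact}

\begin{fact}[Fontaine--Mazur at $2$, \cite{OAI}]\label{FM}
Let $\rho:G_\Q\to\GL_2(\Qb_2)$ be continuous, irreducible, odd, unramified outside finitely many primes, and de Rham at $2$ with distinct Hodge--Tate weights. Then $\rho$ is a Tate twist of the representation attached to a cuspidal eigenform.
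\end{fact}

Fact \ref{FM} has no residual hypothesis. This is essential, since our representations have pro-$2$ image. We use it only in Proposition \ref{alg}.

\subsection{An isogeny theorem over $2$-adic fields}

We work with abelian varieties up to isogeny, and write $V_\ell A$ for the rational Tate module. Let $E$ be a number field. We say that $A/F$ has \emph{type $\GL_2(E)$} if $E$ acts on it over $F$ and $\dim A=[E:\Q]$. For each embedding $\sigma:E\to\Qb_2$ we then have a two-dimensional representation
\[
V_\sigma A=V_2A\otimes_{E\otimes\Q_2,\sigma}\Qb_2 .
\]
We recall two standard properties (see \cite{Ri}). Over $\R$, each $V_\sigma A$ is odd. Over a finite field of odd characteristic, the characteristic polynomial of Frobenius on $V_\sigma A$ is the image under $\sigma$ of a polynomial in $E[T]$ which does not depend on $\sigma$.

\begin{lemma}\label{isog}
Let $F/\Q_2$ be finite, and let $A/F$ have type $\GL_2(E)$ and potentially good reduction. Assume that $\End_{E,G_F}(V_3A)=E\otimes\Q_3$.
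\begin{enumerate}
\item[(i)] Each $V_\sigma A$ is an irreducible representation of $G_F$.
\item[(ii)] Let $A'/F$ have type $\GL_2(E)$. If $V_\sigma A'$ and $V_\sigma A$ have the same traces for every $\sigma$, then $A'$ is isogenous to $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A$ acquire good reduction $\bar A$ over a finite Galois extension $L/F$ with group $\Gamma$. Then $\Gamma$ acts semilinearly on $\bar A$. The algebra $\End_E(\bar A)^\Gamma\otimes\Q_3$ embeds in $\End_{E,G_F}(V_3A)$, so $\End_E(\bar A)^\Gamma=E$. Tate's theorem over finite fields, in its form for $p$-divisible groups \cite{WM}, gives
\begin{equation}\label{cent}
\End_E(\bar A[2^\infty])^\Gamma=E\otimes\Q_2
\end{equation}
in the isogeny category.

(i) Let $D=D_{\mathrm{cris},L}(V_2A)$. The Frobenius endomorphism of $\bar A$ is semisimple, so $D\otimes_{\Q_2}\Qb_2$ is a semisimple $(\varphi,\Gamma)$-module. By \eqref{cent}, its $\sigma$-component has only scalar endomorphisms, and is therefore simple. A $G_F$-stable line in $V_\sigma A$ would give a proper non-zero submodule.

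(ii) By (i), $V_2A\simeq V_2A'$ compatibly with $E$ and $G_F$. So $A'$ has good reduction $\bar A'$ over $L$, by Grothendieck's criterion. By \cite{Ta}, the isomorphism comes from a quasi-isogeny $\iota$ between the $2$-divisible groups over $\mathcal O_L$, which commutes with $E$ and $\Gamma$.

By \eqref{cent} and \cite{WM}, the module $\Hom_E(\bar A,\bar A')^\Gamma\otimes\Q_2$ is free of rank one over $E\otimes\Q_2$, generated by the reduction of $\iota$. Hence $\Hom_E(\bar A,\bar A')^\Gamma$ is a line over $E$. A generator $j$ of this line is the reduction of $\lambda\iota$ for some $\lambda\in(E\otimes\Q_2)^\times$. By the Serre--Tate theorem, a multiple of $j$ lifts to an isogeny over $\mathcal O_L$. The lift is $\Gamma$-invariant, so it descends to $F$.
\end{proof}

\subsection{A family of Prym surfaces}

For $\delta\in\{1,2\}$ put $r=1+\delta t^2$ and $s=\delta(1+r+r^2)$, so that $t^2s=r^3-1$. Consider the genus $3$ curves
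\[
C_t:\quad Y^3=(X^2+ts^2)^2+s^3=X^4+2ts^2X^2+r^3s^3 .
\]
They are smooth over $U=\operatorname{Spec}\Z[1/6,t,1/rs]$. Let $P\to U$ be the Prym scheme of the involution $X\mapsto-X$. It has relative dimension $2$.

For any smooth curve $Y^3=X^4+aX^2+b$ in characteristic $0$, this Prym surface geometrically has multiplication by the rational quaternion algebra $B$ of discriminant $6$ \cite{PS,LS}. By part (ii) below, the generic fibre of $P$ is not of CM type. So $B$ is its whole geometric endomorphism algebra. In particular $B$ is Galois stable and contains the automorphism $\omega:Y\mapsto\zeta_3Y$.

Fix a Sylow $2$-subgroup $\Sigma$ of the absolute Galois group $G_{\Q_2}$.

\begin{lemma}\label{family}
\begin{enumerate}
\item[(i)] The monodromy group of $V_2P$ is a pro-$2$ group.
\item[(ii)] If $t$ is transcendental over $\Q$, then $P_t$ is not geometrically isogenous to a variety defined over $\Qb$.
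\item[(iii)] $P$ has potentially good reduction at every closed point of $\mathbb P^1_\Q$.
\item[(iv)] For at least one choice of $\delta$, there is a neighbourhood $\Omega$ of $0$ in $U(\Q_2)$ such that $\End_B(V_3P_t)^\Sigma=\Q_3$ for all $t\in\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The map $Y:C_t\to\mathbb P^1$ is a composite of two double covers. It is \'etale over the complement $W$ of $\infty$ and the six points $\zeta_3^is$, $\zeta_3^irs$. The direct image of $\F_2$ on $W$ is thus an iterated extension of constant sheaves. Hence the geometric cohomology $H^1(C_t,\F_2)$ is filtered by subquotients of $H^1(W,\F_2)$, on which $G_{\Q(t)}$ acts through $\Gal(\Q(\zeta_3)/\Q)$. So the action on the $2$-torsion of the Jacobian is unipotent, and the action on its $2$-adic Tate module is pro-$2$.

(ii) The Jacobian of $C_t$ is isogenous to the product of $P_t$ and an elliptic curve with $j=0$. If (ii) failed, Torelli's theorem would show that $C_t$, together with $\omega$, is defined over $\Qb$. The five branch points of $C_t\to C_t/\omega$ would then have algebraic cross-ratios. This would make $a^2/b=4(1-r^{-3})$ algebraic.

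(iii) The division algebra $B$ cannot act on the rational character group of a torus of dimension $1$ or $2$.

(iv) The group $\mu_{12}$ acts on $C_0:Y^3=X^4+(3\delta)^3$. It splits $V_3P_0\otimes\Qb_3$ into eigenlines $W_k$ indexed by $k\in(\Z/12)^\times$. The plane $W_1\oplus W_7$ is an eigenspace of $\omega$. Therefore
\[
\End_B(V_3P_0)\otimes\Qb_3=\End(W_1\oplus W_7),
\]
equivariantly for $G_{\Q_2(\zeta_3)}$.

Let $F=\Q_2(\zeta_{12})$, which has degree $4$. Some element of $\Sigma$ fixes $\zeta_3$ and moves $\sqrt{-1}$. It interchanges $W_1$ and $W_7$, so the only diagonal matrices it fixes are the scalars. The group $G_F$ fixes the diagonal matrices and acts on the two off-diagonal lines by characters $\xi^{\pm1}$.

Passing from $\delta=1$ to $\delta=2$ is the quartic twist $X\mapsto 8^{1/4}X$. It multiplies $\xi$ by the Kummer character of $2$. Since $\sqrt2\notin F$, the character $\xi$ is non-trivial on $\Sigma\cap G_F$ for at least one choice of $\delta$. For that choice the assertion holds at $t=0$.

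As $\Sigma$ is pro-$2$, the dimension of its invariants can be computed on a stable lattice modulo $3$. By Krasner's lemma this finite Galois module is locally constant in $t$.
\end{proof}

We fix $\delta$ and $\Omega$ as in (iv).

\section{Step 1 of the main result: matching the primes}

In this section we fix an isomorphism $\theta:G^{[3]}\to G_K(2)^{[3]}$ and prove (c).

The abelianisation of $G$ has torsion, while $G_F(2)$ is free when $F$ has characteristic $2$. So $K$ does not have characteristic $2$. Pulling back Kummer characters along $\theta$ gives an isomorphism
\[
K^\times/K^{\times2}\to\Q^\times/\Q^{\times2},\qquad a\mapsto a^*,
\]
and $(a,b)_K=0$ if and only if $(a^*,b^*)_\Q=0$.

\begin{lemma}\label{two}
The characteristic of $K$ is $0$, $(-1)^*=-1$ and $2^*=2$.
\end{lemma}

\begin{proof}
The identity $(a,-a)=0$ holds in both fields. It gives $(c,-(-1)^*)_\Q=0$ for all $c\in\Q^\times$, so $(-1)^*=-1$. Hence $(-1,-1)_K\neq0$, and $K$ has characteristic $0$.

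Let $\chi:G\to(\Z/8)^\times$ be the cyclotomic character, and let $\chi'$ be the pull-back of that of $K$. They agree modulo $4$, so $\chi'=\chi+4e$ with $e\in H^1(G,\F_2)$.

Let $a\in H^1(G,\F_2)$. By Kummer theory, $a$ lifts to a $\chi$-cocycle modulo $4$, and this lifts to a $\chi$-cocycle $f$ modulo $8$. The same cocycle modulo $4$ also lifts to a $\chi'$-cocycle $f'$ modulo $8$. This follows from Kummer theory over $K$, because such cocycles factor through the metabelian quotient. Writing $f'-f=4k$, we find
\[
k(gh)=k(g)+k(h)+e(g)a(h).
\]
So $e\cup a=0$ for all $a$, and $e=0$. Thus $\chi'=\chi$, which gives $2^*=2$.
\end{proof}

Let $\phi:G\to G^{[3]}$ be the composite of the projection, $\theta$ and restriction to $\Q$. Let $\bar\phi:G\to G^{[2]}$ be the induced map.

\begin{lemma}\label{T}
For each place $w$ of $\Q$ there is a finite set $T_w$ of places such that $\sum_{v\in T_w}n_v\le n_w$ and
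\[
\inv_w(a^*,b^*)=\sum_{v\in T_w}\inv_v(a,b)\qquad(a,b\in\Q^\times).
\]
\end{lemma}

\begin{proof}
The left side is bimultiplicative and satisfies the Steinberg relation. It is therefore a linear form on $\Br_2\Q$, and equals $\sum_{v\in T}\inv_v$ for some set $T$ of places. We may replace $T$ by its complement $T^c$. Let $N_T$ be the group of rational numbers which are squares at every $v\in T$.

Suppose that $a$ is in the radical of this pairing. The id\`ele equal to $a$ on $T$ and to $1$ elsewhere is orthogonal to $\Q^\times$ under the Hilbert symbol. By global duality it equals some $a'\in\Q^\times$ modulo squares. At each place, $a'$ or $aa'$ is a square. By Dirichlet's theorem one of them is a square in $\Q$.

So the radical is $N_T\cup N_{T^c}$. Being a group, it equals one of the two, say $N_T$. Its index is at most $2^{n_w}$, and weak approximation gives the bound on $T$.
\end{proof}

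\begin{prop}\label{dyadic}
$T_2=\{2\}$.
\end{prop}

This is proved in the appendix. Evaluating at $(-1,-1)$ shows that $T_\infty=\{\infty\}$, and that for odd $w$ the set $T_w$ is empty or consists of one odd prime. Now let $q$ be an odd prime, and let $(a,b)$ be ramified exactly at $q$ and $\infty$. Reciprocity for $(a^*,b^*)$ gives an odd prime $w$ with $T_w=\{q\}$.

\begin{lemma}\label{decomp}
If $T_w=\{v\}$, then $H=\bar\phi(D_w)$ is a decomposition group at $v$ in $G^{[2]}$.
\end{lemma}

\begin{proof}
Let $M$ be a number field in the fixed field of $H$. We claim that $M$ has a place of local degree one above $v$. Suppose not. Then all local degrees above $v$ are even. The same holds at any prime $v'\neq v$ which is inert in a quadratic subfield of $M$.

Let $(a,b)$ be ramified exactly at $v$ and $v'$. It splits over $M$, so its pair of characters lifts to a homomorphism $G_M(2)\to U_3(\F_2)$. This homomorphism sends $G^{(2)}$ into the centre, so it kills $G^{(3)}$. Composing it with $\phi|_{D_w}$ gives $\inv_w(a^*,b^*)=0$, contrary to Lemma \ref{T}.

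By compactness, $H$ contains a decomposition group $D$ at $v$. The image of $D$ in the Frattini quotient of $G$ has rank $n_v$, and $H$ is generated by $n_w=n_v$ elements. So $D$ maps onto the Frattini quotient of $H$, and $D=H$.
\end{proof}

\begin{prop}\label{same}
If $q$ is odd and $T_w=\{q\}$, then $w=q$.
\end{prop}

\begin{proof}
After a conjugation, $\bar\phi$ maps $D_2$ onto the image of $D_2$. Let $E$ be an imaginary quadratic field whose completion at $2$ is $\Q_2(\sqrt{-1})$. The continuous homomorphisms $G_E(2)\to\Q_2$ on which $\Gal(E/\Q)$ acts by $-1$ form a line. They kill $G^{(2)}$ and are unramified outside $2$. The line has a unique generator $\psi_E$ which corresponds on $D_2\cap G_E(2)$, under local reciprocity, to
\[
\ell(z)=\frac{\log(z/\bar z)}{\sqrt{-1}}.
\]
If $\mathfrak p$ is a split odd prime of $E$ and $\mathfrak p^h=(\varpi)$, then global reciprocity gives
\begin{equation}\label{frob}
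\psi_E(\Frob_{\mathfrak p})=\pm\,\ell(\varpi)/h\neq0 .
\end{equation}

Choose three distinct such fields $E_i=\Q(\sqrt{d_i})$ in which $q$ splits, and put $E_i^*=\Q(\sqrt{d_i^*})$. By Lemmas \ref{two} and \ref{decomp}, the field $E_i^*$ is imaginary, has completion $\Q_2(\sqrt{-1})$ at $2$, and splits at $w$. Hence
\[
\psi_{E_i}\circ\bar\phi=c_i\,\psi_{E_i^*}
\]
for some $c_i\in\Q_2$. On the index two subgroup of $D_2$ fixing $\sqrt{-1}$, this reads $\ell\circ\bar\phi=c_i\ell$. So $c_i=c$ is non-zero and independent of $i$.

By Lemma \ref{decomp}, $\bar\phi(\Frob_w)$ lies in a decomposition group at $q$. Modulo inertia it equals $\Frob_q^{\,u}$ for some $u\in\Z_2$. Thus
\[
\psi_{E_i^*}(\Frob_w)=(u/c)\,\psi_{E_i}(\Frob_q)\qquad(i=1,2,3).
\]
Let $\varpi_i$ and $\varpi_i^*$ be the elements of \eqref{frob} above $q$ and $w$. The three numbers $\varpi_i/\bar\varpi_i$ are non-zero vectors in distinct Galois eigenspaces of $\Qb^\times\otimes\Q$. So their logarithms are linearly independent over $\Q$, and Fact \ref{six} shows that $u/c$ is rational.

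It follows that $\varpi_1/\bar\varpi_1$ and $\varpi_1^*/\bar\varpi_1^*$ are multiplicatively dependent. Their divisors are non-zero and are supported above $q$ and above $w$ respectively. Hence $w=q$.
\end{proof}

\begin{theorem}\label{step1}
Condition {\rm (a)} implies condition {\rm (c)}.
\end{theorem}

\begin{proof}
We now have $T_v=\{v\}$ for every $v$. Let $a\in\Q^\times$. By Lemma \ref{decomp}, $a$ and $a^*$ are squares at the same places, so $a^*=a$. Therefore $\Q^\times/\Q^{\times2}\to K^\times/K^{\times2}$ is inverse to $a\mapsto a^*$. This gives both clauses of (c).
\end{proof}

\section{Step 2 of the main result: construction of the valuation via modularity}

In this section $K$ satisfies (c). We identify $G_K(2)$ with $G$ by Lemma \ref{res}.

\subsection{The places of $K$}

Let $K_v\subset K(2)$ be the fixed field of $D_v$. Its square classes are those of $\Q_v$, represented by rational numbers. The field $K_\infty$ is Euclidean, because $D_\infty$ has order $2$. Fact \ref{KSfact} gives a valuation $w_2$ on $K_2$.

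\begin{lemma}\label{odd}
For odd $q$, the field $K_q$ has a $2$-henselian valuation $w_q$ of residue characteristic $q$, and $w_q(q)$ is not divisible by $2$. If $\kappa_q$ is its residue field, then $G_{\kappa_q}(2)\to G_{\F_q}(2)$ is an isomorphism.
\end{lemma}

\begin{proof}
The group $D_q$ is torsion-free and metabelian, so Fact \ref{tame} gives a valuation $w_q$. If its residue characteristic were $0$, all square classes would be represented by units, and the inertia group would be trivial. If it were a prime $p\neq q$, every integer congruent to $1$ modulo $4p$ would be a square in $K_q$, which is false. So it is $q$.

The square classes of $K_q$ are $1,n,q,nq$, where $n$ is a non-residue modulo $q$. The value group is not $2$-divisible, so $w_q(q)$ is not divisible by $2$. Hence the square classes of $\kappa_q$ are exactly $1$ and $n$. Thus $G_{\kappa_q}(2)$ is procyclic and maps onto $G_{\F_q}(2)\simeq\Z_2$.
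\end{proof}

For each prime $q$ let $\hat K_q$ be the henselisation of $(K_q,w_q)$, and let $\hat K_\infty$ be the real closure of $K_\infty$.

\begin{lemma}\label{recip}
A class $\beta\in\Br_2K=\Br_2\Q$ has $\inv_v\beta=0$ if and only if it splits over $\hat K_v$. Moreover, $\Q$ is algebraically closed in $K$.
\end{lemma}

\begin{proof}
The field $\hat K_v$ contains a henselisation or real closure of $\Q$ at $v$. Over that subfield the only non-zero class of order $2$ is $(n,q)$ if $v=q$ is odd, and $(-1,-1)$ otherwise. This class does not split over $\hat K_v$. For odd $q$ this follows from Lemma \ref{odd}, and for $v=\infty$ it is clear. For $v=2$ the valuation ring modulo $4$ is $\Z/4$, where $X^2+Y^2+Z^2$ has no primitive zero.

Let $k\subseteq K$ be a number field. Each $\hat K_v$ induces one place $\tilde v$ of $k$ above $v$. If $k\neq\Q$, some finite place $\mathfrak p$ of $k$ is not of this form. Take the quaternion algebra over $k$ ramified exactly at $\tilde\infty$ and $\mathfrak p$. Its class in $\Br_2K$ has exactly one non-zero invariant, contrary to reciprocity.
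\end{proof}

We also need valuations of residue characteristic $0$. Let $u_2$ be the coarsening of $w_2$ by the convex subgroup $\Z\,w_2(2)$. Let $u_\infty$ be the valuation of $K_\infty$ whose ring is the convex hull of $\Q$. For $v\in\{2,\infty\}$ the valuation $u_v$ is $2$-henselian, and its residue field $\kappa_v$ is a subfield of $\Q_v$. We write $u$ for the restriction of $u_2$ to $K$, and
\[
\pi:K\to\Q_2\cup\{\infty\}
\]
for the corresponding place.

Let $\mathcal A$ be an abelian scheme over a connected $\Z[1/2]$-scheme $\mathcal S$, with pro-$2$ monodromy on $V_2\mathcal A$. For $z\in\mathcal S(K)$, the group $G_K$ acts on $V_2\mathcal A_z$ through $G_K(2)=G$. So we may regard $V_2\mathcal A_z$ as a representation of $G_\Q$.

\begin{lemma}\label{spec}
The following hold compatibly with the endomorphisms of $\mathcal A$.
\begin{enumerate}
\item[(i)] Let $v\in\{2,\infty\}$. Suppose that $z$ extends over the ring of $u_v$, with reduction $z_v\in\mathcal S(\Q_v)$. Then the restriction of $V_2\mathcal A_z$ to $G_{\Q_v}$ is $V_2\mathcal A_{z_v}$.
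\item[(ii)] Let $q$ be odd, and suppose that $z$ extends over the ring of $w_q$. Then $V_2\mathcal A_z$ is unramified at $q$. If $z$ reduces to a point with finite residue field $\F_{q^n}$, then $n$ is odd and $\Frob_q^n$ acts as the Frobenius of the fibre at that point.
\end{enumerate}
\end{lemma}

\begin{proof}
By $2$-henselianity, a decomposition subgroup of $G_{K_v}$ maps onto $D_v$. So $D_v$ acts on $V_2\mathcal A_z$ through the surjection $D_v\to G_{\kappa_v}(2)$ and the Tate module of the reduction.

In case (i), the composite $D_v\to G_{\kappa_v}(2)\to G$ is the inclusion, up to conjugacy. In case (ii), the composite $D_q\to G_{\kappa_q}(2)\simeq G_{\F_q}(2)$ is the usual unramified quotient, as one sees on the $2$-power roots of unity. Finally, $n$ is odd because $\kappa_q$ does not contain $\F_{q^2}$.
\end{proof}

\subsection{Primes with algebraic residue}

Let $x\in K$ be transcendental over $\Q$. Call an odd prime $q$ \emph{algebraic for $x$} if the residue of $x$ at $w_q$ is $\infty$ or is algebraic over $\F_q$. The next lemma is a substitute for Chebotarev's theorem for these primes.

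\begin{lemma}\label{cheb}
Let $L/\Q$ be finite Galois, and let $h\in\Gal(L/\Q)$ be a non-trivial element of $2$-power order. There are infinitely many primes $q$, algebraic for $x$, such that $h$ lies in a decomposition group at $q$.
\end{lemma}

\begin{proof}
Let $M$ be the fixed field of $h$, and let $M(\sqrt m)$ be that of $h^2$. Suppose that all primes with the stated property lie in a finite set $S$. Enlarge $S$ so that it contains $2$, $\infty$, the primes ramified in $L$, and the primes above which $m$ is not a unit. Include also a prime below a finite place of $M$ at which $m$ is not a square.

Say that $y\in K$ is \emph{bounded} at a prime $q$ if $w_q(q^ky)\ge0$ for some integer $k$, and at $\infty$ if $u_\infty(y)\ge0$. For each place there is at most one integer $j$ such that $1/(x-j)$ is unbounded there. Replacing $x$ by $1/(x-j)$ does not change which primes are algebraic. So we may assume that $x$ is bounded at every $v\in S$.

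By weak approximation there is a non-zero $b\in\mathcal O_M$ with
\[
\sum_{v\in S}\inv_v\cores_{M/\Q}(m,b)\neq0 .
\]
Multiply $b$ by the square of a rational $S$-integer which is very large at every $v\in S$. Then $1+x/b$ is a square in $\hat K_v\otimes M$ for each $v\in S$. Consider
\[
\beta=\cores_{KM/K}(m,x+b)\in\Br_2K .
\]
By Lemma \ref{recip}, $\sum_{v\in S}\inv_v\beta\neq0$.

Now let $q\notin S$. The algebra $\hat K_q\otimes M$ is a product of unramified extensions of $\hat K_q$, each lying above a prime $\mathfrak q$ of $M$. If $m$ is a square at $\mathfrak q$, then $(m,x+b)$ splits over that factor. If not, the Frobenius of $L/M$ at $\mathfrak q$ generates $\langle h\rangle$. By assumption $q$ is then not algebraic for $x$, so $x+b$ is a unit.

In both cases the class is unramified. Hence, over $\hat K_q$, the class $\beta$ comes from $\Br_2\kappa_q=0$. So $\inv_q\beta=0$ for all $q\notin S$, which contradicts reciprocity.
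\end{proof}

\subsection{Algebraicity of the $2$-adic place}

\begin{prop}\label{alg}
Let $x\in K$ be transcendental over $\Q$, with $\pi(x)\in\Omega$. Then $\pi(x)$ is algebraic over $\Q$. If $\pi(x)=0$, then $V_2P_x$ and $V_2P_0$ have the same traces on an open subgroup of $G_\Q$.
\end{prop}

\begin{proof}
\emph{A variety of type $\GL_2$.} By Lemma \ref{family}(i), $G_K$ acts on $B$ through a finite $2$-group. The action is therefore given by a homomorphism $\bar\tau:G_\Q\to\Aut B$. By Tate's theorem that $H^2(G_\Q,\Q_2/\Z_2)=0$ \cite[\S6]{SeMod}, this lifts to
\[
\tau:G_\Q\to(B\otimes E)^\times\simeq\GL_2(E),
\]
where $E$ is a number field splitting $B$ and the image of $\tau$ is a finite $2$-group.

The action of $G_{\Q(x)}$ on $B$ agrees with $\bar\tau$ on an open subgroup containing the image of $G_K$. Its fixed field $K_1$ is a finite extension of $\Q(x)$ inside $K$. Over $K_1$, twist $P_x\otimes E$ by the cocycle $g\mapsto\tau(g)^{-1}$. This is possible because descent up to isogeny is effective \cite[\S8]{Ri}.

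The twisted Galois action commutes with $B\otimes E=M_2(E)$. So the twist is $A^2$, where $A/K_1$ has type $\GL_2(E)$. By construction, $A^2$ becomes isogenous to $P_x^{[E:\Q]}$ over a constant $2$-extension. Hence $G_{K_1}$ acts on $V_2A$ through a pro-$2$ group. Also, as Galois modules,
\begin{equation}\label{ad}
\End_E(V_3A)\simeq\End_B(V_3P_x)\otimes E .
\end{equation}

\emph{Finite ramification.} Choose a squarefree polynomial $f\in\Q[t]$ of odd degree vanishing at the zeros of $rs$. By Lemma \ref{family}(i) and (iii), some power $e$ of $2$ kills the local monodromy of $V_2P$ at these zeros and at $\infty$. By (c), we can write $f(x)=dy^e$ with $d\in\Q^\times$ and $y\in K$.

Enlarge $K_1$ by adjoining $y$, and let $Z/\Q$ be the smooth projective curve with function field $K_1$. The ramification indices of $x:Z\to\mathbb P^1$ above the bad points are divisible by $e$. By the N\'eron--Ogg--Shafarevich criterion, $A$ extends to an abelian scheme over $Z$. Spread this out to an abelian scheme over a smooth proper curve $\mathcal Z/\Z[1/N]$, with $N$ even and $x:\mathcal Z\to\mathbb P^1$ finite.

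By properness, Lemma \ref{spec} applies to the generic point $z\in\mathcal Z(K)$ at $2$, at $\infty$ and at every $q\nmid N$. So each $V_\sigma A$ is a representation of $G_\Q$ which is odd, unramified outside $N$ and de Rham at $2$. Its Hodge--Tate weights are $\{0,1\}$, since two copies of it agree with $V_2P_{\pi(x)}\otimes\Qb_2$ on an open subgroup of $G_{\Q_2}$.

The fibre $A_{z_2}$ has potentially good reduction, as in Lemma \ref{family}(iii). By \eqref{ad} and Lemma \ref{family}(iv), it satisfies the hypothesis of Lemma \ref{isog} over every finite $F/\Q_2$ with $G_F\supseteq\Sigma$. In particular $V_\sigma A$ is irreducible.

\emph{Modularity.} Fix an embedding $\sigma_0$. By Fact \ref{FM}, $V_{\sigma_0}A$ occurs in the Tate module of the abelian variety of a weight two newform. Extend $E$ so that $\sigma_0(E)$ contains the coefficient field, and extend the coefficients of $A$ accordingly. We obtain $A'/\Q$ of type $\GL_2(E)$ with
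\[
V_{\sigma_0}A'\simeq V_{\sigma_0}A .
\]

\emph{The other embeddings.} Let $q$ be a large prime which is algebraic for $x$. Then $z$ reduces at $w_q$ to a closed point of odd degree $n$. By Lemma \ref{spec}(ii), the characteristic polynomials of $\Frob_q^n$ on the $V_\sigma A$ come from a single polynomial over $E$. The same holds for $A'$. The two polynomials agree under $\sigma_0$, so they are equal. Hence, for every $\sigma$,
\begin{equation}\label{tr}
\tr(g\mid V_\sigma A)=\tr(g\mid V_\sigma A')
\end{equation}
whenever $g$ is a power of $\Frob_q^n$.

We claim that \eqref{tr} holds whenever the image of $g$ in $\Aut(V_2A\oplus V_2A')$ lies in a pro-$2$ subgroup. Choose stable lattices for the two representations in \eqref{tr}, and let $L$ be the field they cut out modulo $2^k$. The image $h$ of $g$ in $\Gal(L/\Q)$ has $2$-power order. By Lemma \ref{cheb}, either $h=1$ or $h$ is conjugate to a power of $\Frob_q$ for a prime $q$ as above. Since $n$ is odd, $h$ is then conjugate to a power of $\Frob_q^n$. So \eqref{tr} holds modulo $2^k$ for every $k$, which proves the claim.

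\emph{The isogeny.} The image of $G_{\Q_2}$ in $\Aut(V_2A\oplus V_2A')$ is a compact $2$-adic Lie group. The image of $\Sigma$ is a Sylow $2$-subgroup of it, and so is open. Let $G_F$ be the preimage of that subgroup. Then \eqref{tr} holds on $G_F$, and Lemma \ref{isog} shows that $A_{z_2}$ and $A'$ are isogenous over $F$.

Therefore $P_{\pi(x)}^{[E:\Q]}$ is geometrically isogenous to $A'^2$, which is defined over $\Q$. By Lemma \ref{family}(ii), $\pi(x)$ is algebraic. Finally, \eqref{tr} holds on an open subgroup of $G_\Q$. Summing it over $\sigma$ and using this isogeny gives the last assertion.
\end{proof}

\begin{prop}\label{hens}
The valuation $u$ is $2$-henselian.
\end{prop}

\begin{proof}
By Lemma \ref{family}(ii) the family $P$ is not isotrivial. So the identity component of its algebraic geometric monodromy group is the form of $\mathrm{SL}_2$ which centralises $B$. By Hilbert irreducibility \cite[\S10.6]{SeMW}, there is $t_1\in U(\Q)$ such that $G_\Q$ acts on $V_2P_{t_1}$ through the full monodromy group.

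Let $m$ be a multiple of the order of the Galois action on $B$, and of the order of every root of unity of degree at most $16$. We claim that the open set
\[
O=\{g\in G_\Q:\ \tr(g^m\mid V_2P_{t_1})\neq\tr(g^m\mid V_2P_0)\}
\]
is dense. Let $H$ be a small open subgroup. Then $[H,H]$ acts trivially on $V_2P_0$, because $P_0$ is of CM type, and it acts on $V_2P_{t_1}$ with Zariski dense image in $\mathrm{SL}_2$. Over $\Qb_2$, any $g$ acts on $V_2P_{t_1}$ as a tensor product $c\otimes b$ of $2\times2$ matrices, with $b^m$ scalar. The function $h\mapsto\tr((ch)^m)$ is not constant on $\mathrm{SL}_2$. So $g[H,H]$ meets $O$.

Suppose that $y\in1+\mathfrak m_u$ is not a square. It lies in the square class of a rational non-square $d$. By Chebotarev's theorem there is a large prime $q$ such that $d$ is a non-residue modulo $q$ and $\Frob_q\in O$.

Then $y$ is not a square in $K_q$, so $y-1$ lies in $\mathfrak m_u$ but not in $\mathfrak m_{w_q}$. On the other hand, $q$ lies in $\mathfrak m_{w_q}$ but not in $\mathfrak m_u$. So $u$ and $w_q|_K$ are incomparable. By approximation \cite[Theorem 3.2.7]{EP}, there is $x\in K$ with $\pi(x)=0$ and with the same residue as $t_1$ at $w_q$. This $x$ is zero or transcendental.

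By Lemma \ref{spec}(ii), $\Frob_q$ has the same eigenvalues on $V_2P_x$ and on $V_2P_{t_1}$. By Proposition \ref{alg}, these differ by roots of unity from its eigenvalues on $V_2P_0$. All the eigenvalues have degree at most $4$ over $\Q$, so $m$ kills these roots of unity. This contradicts $\Frob_q\in O$.
\end{proof}

\begin{proof}[Proof of Theorem 1]
The implications (d)$\Rightarrow$(b)$\Rightarrow$(a) are standard, and (a)$\Rightarrow$(c) is Theorem \ref{step1}.

Assume (c). The valuation $u$ is $2$-henselian by Proposition \ref{hens}. Its value group is $2$-divisible, because $K^\times=\Q^\times K^{\times2}$. Every element of its residue field $k$ can be moved into $\Omega$ by a power of $2$. So $k$ is algebraic over $\Q$, by Proposition \ref{alg}. By $2$-henselianity, $k$ also satisfies (c). Lemma \ref{recip}, applied to $k$, gives $k=\Q$.

For uniqueness, fix an ordering of $K$. The ring of any valuation as in (d) is convex, since $1+\mathfrak m$ consists of squares. Its residue field is archimedean, so the ring is the convex hull of $\Q$.
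\end{proof}

\section{Application: the pro-2 birational section conjecture}

Let $X$ be a complete, geometrically integral variety over $\Q$. A \emph{$\Q$-valuation} of $\Q(X)$ is a valuation with residue field $\Q$. A section of
\begin{equation}\label{proj}
G_{\Q(X)}(2)\to G_\Q(2)
\end{equation}
\emph{lies over} such a valuation if its image is contained in the decomposition group of a prolongation to $\Q(X)(2)$.

\begin{theorem}
Every section of \eqref{proj} lies over a unique $\Q$-valuation, and the prolongation is also unique. In particular, if there is a section then $X(\Q)\neq\emptyset$.
\end{theorem}

\begin{proof}
Let $K\subset\Q(X)(2)$ be the fixed field of the image. By Lemma \ref{res} it satisfies (c). Let $u$ be the valuation given by Theorem 1. Its restriction to $\Q(X)$ is a $\Q$-valuation, and the section fixes its unique prolongation to $K(2)=\Q(X)(2)$. The centre of $u$ on $X$ is a rational point.

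Conversely, suppose that the section fixes a prolongation of some $\Q$-valuation. The restriction of this prolongation to $K$ is $2$-henselian with $2$-divisible value group. Its residue field lies in $\Q(2)$ and is fixed by $G$, so it is $\Q$. The restriction therefore equals $u$.
\end{proof}

On a smooth complete curve the $\Q$-valuations are the rational points, so Corollary 1 follows.

\begin{rmk}
The statement for absolute Galois groups is a formal consequence. The fixed field $K$ of a section of $G_{\Q(X)}\to G_\Q$ satisfies (c). Its henselisation at $u$ has residue field $\Q$, so the Galois group of the henselisation maps onto $G_\Q$. Hence $K$ is henselian.
\end{rmk}

\appendix
\section{Ruling out the exceptional case at 2}

We prove Proposition \ref{dyadic}. The computation is a shortened form of \cite[Appendix B]{KS}. As in \cite{MTT}, it uses only the Steinberg relation and points on conics. It therefore applies to a quotient of the square class group.

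Let $\lambda(x)$ be the image of $x^*$ in $\Q_2^\times/\Q_2^{\times2}$, and write $x\sim c$ for $\lambda(x)=c$. Let $\alpha$ be the class of $2$, and let $\beta,\gamma$ be the classes of $5$ and $10$ in either order. By Lemma \ref{two}, $-1\sim-1$ and $2\sim\alpha$.

Suppose that $x\sim c$ and $y\sim c'$ with $c'\neq-c$. The Steinberg relation gives $\lambda(x+y)\in c\boxplus c'$, where $c\boxplus c'=c\,(1\boxplus cc')$ and
\[
1\boxplus1=\{1,\alpha,\beta,\gamma\},\qquad
1\boxplus\alpha=\{1,\alpha,-\beta,-\gamma\},\qquad
1\boxplus-\alpha=\{\pm1,\pm\alpha\}.
\]
These rules remain valid under all permutations of $\alpha,\beta,\gamma$.

Conversely, let $c'\in1\boxplus c$ with $c'\neq1,c$. There is $j\in\Q$ such that $j$ and $1+j$ have the $2$-adic classes $c$ and $c'$. Choose $a,b\in K^\times$ with $a^*=j$ and $b^*=1+j$. Then $(-a,b)_K=0$, so $b=Y^2+aZ^2$ with $YZ\neq0$. The element $x=aZ^2/Y^2$ satisfies $x\sim c$ and $1+x\sim c'$. In particular there are $x,y\in K$ with
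\[
x\sim\beta,\quad1+x\sim-\alpha,\qquad y\sim-\gamma,\quad1+y\sim-1 .
\]
Note that $\lambda(3)\in1\boxplus\alpha$.

\medskip\noindent\textbf{Case 1: $3\sim1$ or $3\sim\alpha$.}
We first show that $1-x\sim1$. Since $1-x=2-(1+x)$, its class lies in $(1\boxplus-\beta)\cap(\alpha\boxplus\alpha)=\{1,\beta\}$. Suppose that $1-x\sim\beta$. From $1+2x=(1+x)+x=(1-x)+3x$ we get
\[
\lambda(1+2x)\in(1\boxplus\gamma)\cap(-\alpha\boxplus\beta)\cap(\beta\boxplus\lambda(3)\beta).
\]
This set is empty if $3\sim1$, and is $\{-\alpha\}$ if $3\sim\alpha$. In the second case, $1+3x=(1-x)+4x=(1+2x)+x$ gives
\[
\lambda(1+3x)\in(1\boxplus\gamma)\cap(\beta\boxplus\beta)\cap(-\alpha\boxplus\beta)=\emptyset .
\]
So $1-x\sim1$.

Next, $1-y=2-(1+y)$ has class in $(1\boxplus\gamma)\cap(\alpha\boxplus1)=\{1,-\beta\}$. If $1-y\sim-\beta$, then $x'=-1/y$ satisfies $x'\sim\gamma$, $1+x'\sim-\alpha$ and $1-x'\sim\gamma$. This contradicts the previous paragraph with $\beta$ and $\gamma$ interchanged. So $1-y\sim1$.

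Now $1-xy=(1+y)-y(1+x)=(1-y)+y(1-x)$ gives
\[
\lambda(1-xy)\in(1\boxplus\alpha)\cap(-1\boxplus-\beta)\cap(1\boxplus-\gamma)=\emptyset .
\]
So Case 1 does not occur, and we may choose the labels so that $3\sim-\beta$. Then $5=1+4=2+3$ has class $\alpha$ or $\beta$.

\medskip\noindent\textbf{Case 2: $3\sim-\beta$ and $5\sim\alpha$.}
From $1-3y=(1+y)-4y$ and $1-2y=(1+y)-3y$ we get
\begin{align*}
\lambda(1-3y)&\in(1\boxplus-\alpha)\cap(-1\boxplus\gamma)=\{\pm1\},\\
\lambda(1-2y)&\in(1\boxplus\beta)\cap(-1\boxplus-\alpha)=\{\beta,-\alpha\}.
\end{align*}
The last set does not meet $1\boxplus-\gamma$. So $1-2y=(1-3y)+y$ forces $1-3y\sim-1$. Then $1-5y=(1+y)-6y=(1-3y)-2y$ gives
\[
\lambda(1-5y)\in(1\boxplus\beta)\cap(-1\boxplus-1)\cap(-1\boxplus\beta)=\emptyset .
\]
So Case 2 does not occur either.

\medskip
We are left with $3\sim-\beta$ and $5\sim\beta$. Then $\inv_2((-1)^*,3^*)$ and $\inv_2(2^*,5^*)$ are both non-zero. The algebra $(-1,3)$ is ramified exactly at $2$ and $3$, and $(2,5)$ exactly at $2$ and $5$. If $2\notin T_2$, Lemma \ref{T} would give $3,5\in T_2$, although $n_3+n_5>n_2$. Hence $2\in T_2$, and the same bound gives $T_2=\{2\}$. \qed

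\end{document}
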